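# Near-Optimal Multi-Parameter Auctions via Juntas

Claude

*Autonomous unpublished manuscript*

**Abstract**

A seller who faces single-parameter agents can maximize revenue under any feasibility constraint, given only an algorithm that maximizes welfare (Myerson, 1981). Chawla, Hartline and Kleinberg (2007) began the search for an analogue in which an agent has many independent values. The known results give constant factors for particular constraints, give approximation schemes for single-buyer, symmetric or additive special cases, or take time exponential in the number of values per agent.

We give a polynomial-time approximation scheme for *every* downward-closed feasibility constraint, any number of agents and any number of items. The algorithm sees the constraint only through a welfare-maximization oracle. Its mechanism is exactly Bayesian incentive compatible and earns a $1-\epsilon$ fraction of the optimal revenue of any randomized mechanism. We assume that the values are independent and have thin tails. This class contains all monotone hazard rate distributions, and it excludes power laws. The scheme rests on a structural theorem: under any menu, an agent's utility is nearly determined by a constant number of his values. Consequently the seller needs to screen each agent on only a constant number of items, and can sell everything else at externality-based prices with an entry fee.

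## 1 Introduction

Myerson (1981) solved revenue maximization for agents with one private value. The seller replaces values by virtual values and then maximizes welfare, so the feasibility constraint matters only through the ability to optimize over it. With several private values per agent the situation changes. Exact optimization is intractable even for one additive or unit-demand buyer with independent values (Daskalakis et al., 2014; Chen et al., 2015).

Chawla, Hartline and Kleinberg (2007) showed that independence nevertheless permits approximation. They gave a 3-approximation to the optimal pricing for one unit-demand buyer. Constant factors followed for lotteries, for many buyers and for richer valuations (Chawla et al., 2010, 2015; Yao, 2015; Cai et al., 2016; Cai and Zhao, 2017; Babaioff et al., 2020; Cai et al., 2022). These results exploit the structure of particular constraints. Under general downward-closed constraints, sequential posted prices lose a factor $\Omega(\log n/\log\log n)$ with $n$ agents (Chawla et al., 2010).

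Much less is known about losing only an $\epsilon$ fraction. Cai, Daskalakis and Weinberg (2012) reduce revenue to welfare under arbitrary constraints. Their running time is polynomial in the number of types, which is exponential in the number of independent values. Polynomial-time schemes are known for symmetric instances (Daskalakis and Weinberg, 2012), and for additive bidders with monotone hazard rate (MHR) values who are identically distributed or few in number (Cai and Huang, 2013). They are also known for deterministic pricing to one unit-demand buyer (Cai and Daskalakis, 2011; Bowers et al., 2025). Kothari et al. (2019) give a quasi-polynomial scheme for the optimal mechanism for one unit-demand buyer; see Jin and Lu (2026) for a recent account. Kothari et al. ask for a polynomial-time scheme, and for any subexponential scheme with many buyers.

We consider the following problem, which contains all of the additive and unit-demand settings above.

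**Definition 1 (Bayesian Multi-parameter Auction Problem (BMAP))**
*Given,*
- *$n$ agents and a set $E=E_1\cup\dots\cup E_n$ of $m$ items, where the $E_i$ are disjoint,*
- *a downward-closed family $\mathcal F\subseteq 2^E$ of feasible outcomes, and*
- *independent values $v_e\ge0$, with agent $i$ valuing outcome $S$ at $\sum_{e\in S\cap E_i}v_e$.*

*Goal: compute a Bayesian incentive compatible, individually rational mechanism of maximum expected revenue.*

An item is thus a pair of an agent and a good. The family $\mathcal F$ encodes both limited supply and constraints on demand. For example, unit-demand bidders correspond to bipartite matchings. For thin-tailed values (Definition 2), which include MHR values, we show that:

- The utility of an agent under any menu is close to a *junta*, that is, a function of a constant number of his values.
- Nearly optimal revenue is obtained from *junta menus*. The agent selects, for a fee, one of a constant number of lotteries over a constant number of items. He may add any other items, and he pays a multiple of the externality that his purchase imposes.
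- Given an oracle that finds a maximum-weight set in $\mathcal F$, a $(1-\epsilon)$-optimal mechanism can be computed and run in time polynomial in $m$. It is exactly incentive compatible.

For thin tails this answers the algorithmic questions of Kothari et al. for unit-demand and additive buyers, and it extends the answer to every downward-closed constraint. To our knowledge, no polynomial-time scheme was known even for asymmetric unit-demand bidders with uniformly distributed values.

Section 3 proves the junta theorem. It builds on the argument of Friedgut (1998) for Boolean functions; see Feldman and Vondrák (2016) and Austin (2016) for related real-valued results. The closest precedent in auction design is Cai and Huang (2013), who treat a few outlying items separately in the additive case.

Section 4 introduces a concave relaxation, which tests incentives only against the resampling of a few values. We show that its solutions can be converted into junta menus, whatever the seller's cost function. The conversion uses an iterated pigeonhole argument, as in strong regularity (Alon et al., 2000), and the price discount of Nisan (see Balcan et al., 2005).

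Section 5 gives the algorithm. It converts one agent at a time while preserving the allocations of the others, in the spirit of Hartline et al. (2011). It replaces the linear programs of Cai et al. (2012) by an approachability process (Blackwell, 1956) that never lists the types. The last step makes interim allocations exact. Alaei (2014), Dughmi et al. (2021) and Bhawalkar et al. (2024) achieve this by attenuation or Bernoulli factories in other settings.

Our result has two limitations. It does not cover power-law tails, and the exponent of the running time grows very quickly with $1/\epsilon$.

## 2 Notation and preliminaries

We identify a lottery over sets with its vector of marginal probabilities. Let $P$ be the convex hull of the indicator vectors of $\mathcal F$, and let $P_i=\{x_i:(x_i,0)\in P\}$. We assume that every singleton is feasible and that no $v_e$ is identically zero, since other items can be deleted. For $b\ge0$, let $h(b)=\max_{x\in P}b\cdot x$, and let $\mathcal O(b)$ be a maximizer chosen by a fixed rule.

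A *rule* for agent $i$ maps his types to $P_i$. An *allocation algorithm* $\mathcal A$ maps type profiles to $P$. Its *interim rules* are $X_i(v_i)=\mathbf E_{v_{-i}}[\mathcal A(v)_i]$. A mechanism with interim rules $X_i$ and interim payments $p_i$ is *Bayesian incentive compatible* (BIC) if the report $s=v_i$ maximizes $v_i\cdot X_i(s)-p_i(s)$. It is *individually rational* (IR) if this maximum is non-negative. We write $\mathcal R^*$ for the supremum of the revenue of such mechanisms, and $\mathcal W=\mathbf E[h(v)]$ for the optimal welfare.

**Thin tails**

Let $V_e(q)=\inf\{\theta\ge0:\mathbf{Pr}[v_e>\theta]\le q\}$, and let $A_e(q)=\int_0^qV_e$. We assume that the mean $\mu_e=A_e(1)$ is finite. We generate $v_e$ as $V_e(q_e)$ for a uniform *quantile* $q_e$. Formally a type is a vector of quantiles, but we denote it by its vector of values.

**Definition 2 (Thin tails)** *Fix numbers $q_\epsilon\in(0,1)$, one for each $\epsilon\in(0,1)$, called the* modulus. *The values have* thin tails *if*
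$$q\,V_e(q)\ge(1-\epsilon)A_e(q)\qquad\text{for all } e,\ \epsilon \text{ and } 0<q\le q_\epsilon .$$

In words, a price that is rarely accepted extracts most of the value of those who accept it. The condition is invariant under scaling, and different items may have unrelated distributions.

Every MHR distribution qualifies with $q_\epsilon=e^{-1/\epsilon}$. Indeed $V(e^{-x})$ is concave in $x$, so $V(s)\le V(q)\ln(1/s)/\ln(1/q)$ for $s\le q$. Integrating gives $A(q)\le qV(q)(1+1/\ln(1/q))$. Regularity is not required. For example, any distribution whose largest value has probability at least a fixed constant qualifies. So do log-normal distributions with bounded shape parameter.

Throughout, a *constant* depends only on the modulus and on the desired accuracy. We write $q_*=q_{1/4}$.

**Fact 1** *If $q'\le q\le q_\epsilon$, then $A_e(q')\le(q'/q)^{1-\epsilon}A_e(q)$. Moreover, $\mathbf E[v_e^2]\le2\mu_e^2/q_*^2$.*

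*Proof:* The definition says that $(\ln A_e)'(q)\ge(1-\epsilon)/q$, which gives the first claim. With $\epsilon=1/4$, this claim and $V_e(q)\le A_e(q)/q$ give $V_e(q)\le\mu_eq^{-1/4}/q_*$ for every $q$. Square and integrate. □

We scale money so that $\max_eV_e(q_*)=1$. Then $\mu_e\le A_e(q_*)/q_*\le2$, so $\mathcal W\le2m$. Posting the price 1 for a single item shows that $\mathcal R^*\ge q_*$.

**Two standard tools**

For $f:\{0,1\}^N\to\{0,1\}$ and a uniform input, let $I_j(f)$ be the probability that flipping bit $j$ changes $f$.

**Fact 2 (Friedgut (1998))** *For every set $J$ of bits and every integer $d\ge1$,*
$$\mathbf E\big|f-\mathbf E[f\mid J]\big|\le\frac1d\sum_jI_j(f)+3^d\sum_{j\notin J}I_j(f)^{3/2}.$$

*Proof:* The left side equals $2\sum_{S\not\subseteq J}\hat f(S)^2$. Since $\sum_{S\ni j}\hat f(S)^2=I_j/4$, the sets with $|S|>d$ have total weight at most $\sum_jI_j/(4d)$. For $j\notin J$, let $g=\sum_{S\ni j}\hat f(S)\chi_S$, where the $\chi_S$ are the Fourier characters. Hypercontractivity (O'Donnell, 2014, Chapter 9) gives $\|g^{\le d}\|_2^2\le3^d\|g\|_{4/3}^2=3^dI_j^{3/2}/4$. These terms cover the remaining sets. □

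**Fact 3 (Zinkevich (2003))** *Let $\mathcal K$ be a closed convex set of diameter $D$ in a Hilbert space. Let $y^1\in\mathcal K$, and let $y^{t+1}$ be the projection of $y^t+g^t/\sqrt T$ onto $\mathcal K$. Then every $y\in\mathcal K$ satisfies*
$$\operatorname{avg}_{t\le T}\langle g^t,y-y^t\rangle\le\frac{D^2+\operatorname{avg}_{t\le T}\|g^t\|^2}{2\sqrt T}.$$

**The computational model**

The algorithm has an oracle for $\mathcal O$. By the ellipsoid method it can therefore solve linear and convex quadratic programs over $P$, and write points of $P$ as lotteries over $\mathcal F$ (Grötschel et al., 1988). The distributions are given in one of two ways.

- **(Discrete explicit)** Supports and probabilities are listed as rational numbers. Time is polynomial in the input length, with exact draws from such lists as a primitive.
- **(Continuous with oracles)** We can evaluate each $V_e$ and draw uniform quantiles. We count oracle calls, arithmetic operations, and programs of polynomial size of the kind just described.

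A rule is *explicit* if it can be evaluated at any given type in polynomial time.

## 3 Utilities are close to juntas

In this section and the next we consider one agent and drop his index. A *utility function of value at most $w$* is a convex non-decreasing function $u$ on the non-negative orthant, with $u(0)=0$, that has subgradients $x(v)\ge0$ satisfying $\mathbf E[v\cdot x(v)]\le w$. The *influence* of item $e$ is
$$\mathrm{Inf}_e=\mathbf E[u(v)-u(0,v_{-e})].$$
Convexity gives $\mathrm{Inf}_e\le\mathbf E[v_ex_e(v)]$ and $u(v)\le v\cdot x(v)$. Hence $\sum_e\mathrm{Inf}_e\le w$ and $\mathbf E[u]\le w$.

We divide the quantiles of each item into $B$ intervals of equal length, called *buckets*. Let $\bar u$ be the expectation of $u$ conditioned on the buckets of all items. We first show that little is lost in passing to $\bar u$, however many items there are.

**Lemma 4** *If $\epsilon\le1/2$ and $B\ge1/(\epsilon^2q_\epsilon)$, then $\mathbf E|u-\bar u|\le2\epsilon w$.*

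*Proof:* Let $v'$ be a copy of $v$ resampled within the same buckets. By Jensen's inequality, and by changing one coordinate at a time,
$$\mathbf E|u-\bar u|\le\sum_e\mathbf E|u(v)-u(v'_e,v_{-e})|.$$
We bound term $e$ by $2\epsilon\,\mathbf E[v_ex_e(v)]$.

Fix $v_{-e}$. As a function of $v_e$, the utility is a constant plus $\int(v_e-\theta)^+\,d\rho(\theta)$ for a non-negative measure $\rho$, and $x_e(v)\ge\rho([0,v_e))$. It therefore suffices to consider $\psi(s)=(s-\theta)^+$. For $q=\mathbf{Pr}[v_e>\theta]$, we must show that
$$\mathbf E|\psi(v_e)-\psi(v'_e)|\le2\epsilon\,\mathbf E[v_e;\,v_e>\theta]=2\epsilon A_e(q).$$

Put $V_e(s)=0$ for $s\ge1$. Every value in the bucket of quantile $s$ is at least $V_e(s+1/B)$. So the left side is at most
$$2\int_0^1\big[\psi(V_e(s))-\psi(V_e(s+1/B))\big]ds=2\int_0^{1/B}\psi(V_e(s))\,ds .$$
If $q\le q_\epsilon$, the last integral is at most $A_e(q)-q\theta\le\epsilon A_e(q)$, because $\theta\ge V_e(q)$. If $q>q_\epsilon$, Fact 1 bounds it by $A_e(1/B)\le(Bq_\epsilon)^{-1/2}A_e(q_\epsilon)\le\epsilon A_e(q)$. □

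**Theorem 5** *For every $\epsilon\in(0,1)$ there are constants $B$ and $\delta>0$ with the following property. Let $u$ be a utility function of value at most $w$, and let $J=\{e:\mathrm{Inf}_e>\delta w\}$. Let $\hat u$ be the expectation of $u$ conditioned on the buckets of $J$. Then $|J|\le1/\delta$ and $\mathbf E|u-\hat u|\le\epsilon w$.*

*Proof:* Choose a power of two $B$ for which Lemma 4 gives $\mathbf E|u-\bar u|\le\epsilon w/2$. Encode each bucket by $\log_2B$ uniform bits. Call a bit *outside* if its item is not in $J$.

Write $\bar u=\int_0^\infty f_s\,ds$, where $f_s=\mathbf 1[\bar u>s]$. Let $j$ be a bit of item $e$. The conditional expectation of $u(0,v_{-e})$ given the buckets lies below $\bar u$ and does not depend on $j$. Hence
$$\int_0^\infty I_j(f_s)\,ds=\mathbf E\big|\bar u-\bar u^{\oplus j}\big|\le2\,\mathrm{Inf}_e, \tag{1}$$
where $\bar u^{\oplus j}$ is $\bar u$ with bit $j$ flipped.

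Choose $d$, and then $\sigma\in(0,1)$, such that $2\log_2B\,(1/d+3^d\sqrt\sigma)\le\epsilon/4$. Call a level $s$ *good* if $I_j(f_s)\le\sigma$ for every outside bit. By Fact 2 and (1), the integral of $\mathbf E|f_s-\mathbf E[f_s\mid J]|$ over the good levels is at most $\epsilon w/4$.

The functions $f_s$ decrease with $s$. So the levels split into at most $5/\sigma$ intervals, on each of which $\mathbf E f_s$ varies by at most $\sigma/4$. On such an interval each $I_j(f_s)$ varies by at most $\sigma/2$. If the interval contains a bad level, then some outside bit has $I_j(f_s)>\sigma/2$ throughout it. By (1) its length is at most $4\delta w/\sigma$.

The bad levels therefore have total length at most $20\delta w/\sigma^2$, and the integrand is at most 1. Taking $\delta=\epsilon\sigma^2/80$ gives $\mathbf E|\bar u-\hat u|\le\epsilon w/2$. The bound on $|J|$ follows from $\sum_e\mathrm{Inf}_e\le w$. □

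**Corollary 6** *Let $u$ be a utility function of value at most $w>0$.*

*(a) For every $\epsilon>0$ there is a constant $\beta>0$ such that $\mathbf E[u;\mathcal E]\le\epsilon w$ for every event $\mathcal E$ of probability at most $\beta$.*

*(b) There is a constant $c\in(0,1]$, which we take to be a power of two, such that $\mathbf E[u]\ge w/2$ implies $\mathbf{Pr}[u\ge w/8]\ge c$.*

*Proof:* The function $\hat u$ of Theorem 5 is at most $B^{1/\delta}w$, which gives (a). For (b), apply (a) with $\epsilon=1/4$. If the event $u\ge w/8$ had probability at most $\beta$, then $\mathbf E[u]\le w/8+w/4$. □

**Corollary 7** $\mathcal W\le8\mathcal R^*/c$.

*Proof:* Run the VCG mechanism, and let $w_i$ be agent $i$'s expected value. His interim utility $u_i(v_i)=\mathbf E_{v_{-i}}[h(v)-h(0,v_{-i})]$ is a utility function of value $w_i$. If $\mathbf E[u_i]\le w_i/2$, he pays at least $w_i/2$ in expectation.

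Otherwise charge him an entry fee of $w_i/8$. When the interim utility of his report is below the fee, keep the report in the auction but give and charge him nothing. This is BIC and IR, and it leaves the other agents unaffected. By Corollary 6(b) it earns at least $cw_i/8$ from him. □

## 4 Approximating revenue by junta menus

### 4.1 A concave relaxation

Let $X$ be a rule, and let $\hat u\ge0$ be a function that we view as a proposal for the agent's utility. For a set $J$ of items, let $v'$ be obtained from $v$ by resampling the coordinates in $J$. Define
$$\Delta_J=\mathbf E\Big[\big(\hat u(v)+(v'-v)\cdot X(v)-\hat u(v')\big)^+\Big].$$
This is the expected gain of type $v'$ from reporting $v$.

**Definition 3 (Score)** *For parameters $\epsilon$, $k$ and $\Lambda\ge1$, the* score *of $(X,\hat u)$ is*
$$\mathcal S(X,\hat u)=(1-\epsilon)\,\mathbf E[v\cdot X(v)]-\mathbf E[\hat u(v)]-\Lambda\max_{|J|\le k}\Delta_J .$$

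The score is jointly concave in $X$ and $\hat u$. The next lemma shows that it nearly bounds revenue from above, even when $\hat u$ is restricted to be a junta.

**Lemma 8** *For all $\epsilon,k,\Lambda$ there are constants $B,k'$ such that the following holds. Let $(X,p)$ be the interim rule and payment of an agent in a BIC and IR mechanism, and let $w=\mathbf E[v\cdot X(v)]$. Then some function $\hat u$ of the buckets of at most $k'$ items, with $0\le\hat u\le B^{k'}w$, satisfies*
$$\mathcal S(X,\hat u)\ge\mathbf E[p]-2\epsilon w .$$

*Proof:* Let $u_0(v)=\max\{0,\sup_s(v\cdot X(s)-p(s))\}$, and let $u=u_0-u_0(0)$. Then $u$ is a utility function with subgradients $X(v)$, and $\mathbf E[p]\le w-\mathbf E[u]$.

Apply Theorem 5 with accuracy $\epsilon/(2\Lambda)$. We have $\mathbf E[\hat u]=\mathbf E[u]$. Since $u(v')\ge u(v)+(v'-v)\cdot X(v)$, every $J$ satisfies $\Delta_J\le2\,\mathbf E|u-\hat u|\le\epsilon w/\Lambda$. □

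### 4.2 From scores to menus

A *cost function* is a continuous non-decreasing function $C$ on $P_i$ with $C(0)=0$. In Section 5 it will measure the agent's externality on the others.

**Definition 4 (Junta menu)** *A* junta menu *consists of a set of* designated *items, a* rate *$\kappa\ge0$, and a list of* entries *$(a,f)$. Here $a\in P_i$ is supported on the designated items, and $f\ge0$ is a fee. The agent may decline. Otherwise he chooses an entry and any $x\in P_i$ that agrees with $a$ on the designated items, and he pays $f+\kappa C(x)$.*

Ties are broken by a fixed rule. The *profit* of a menu is the expectation of the payment minus $C(x)$.

**Theorem 9** *For every $\epsilon\in(0,1)$ there are constants $k,\Lambda,K$ such that the following holds. For every cost function $C$, rule $X$ and function $\hat u\ge0$, some junta menu has profit at least*
$$\mathcal S(X,\hat u)-\mathbf E[C(X(v))].$$
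*The menu has at most $K$ designated items and $K$ entries. Its rate is $1+\eta$ or $1+2\eta$, where $\eta$ is the largest power of two not exceeding $\epsilon/28$. With $w=\mathbf E[v\cdot X(v)]$, its fees are at most $Kw$, and its fees and amounts are multiples of a power of two that is at least $w/K$.*

*Proof:* We may assume that the target is positive, since otherwise the empty menu suffices. Change the unit of money by a power of two so that $1/2<w\le1$. Then $\mathbf E[C(X)]\le1$, and $\Delta_J\le1/\Lambda$ for all $|J|\le k$. The constants $k$ and $\Lambda$ are fixed in Steps 3 and 5.

**Step 1. Bounding the available surplus.** Consider the menu with no designated items, no fee and rate $1+\eta$. Let $x(v)$ be the agent's purchase and $H(v)$ his utility. Then $H$ is a utility function of value $W=\mathbf E[v\cdot x(v)]$. Put $K_0=\max\{4/\eta,\,8/c\}$.

Suppose that $W>K_0$. If $\mathbf E[H]\le W/2$, the agent pays at least $W/2$, and the profit is at least $\eta W/4\ge1$. Otherwise Corollary 6(b) shows that an added fee of $1/c$ is accepted with probability at least $c$, so the profit is again at least 1. Either case proves the theorem.

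So assume that $W\le K_0$. By Corollary 6(a) there is a constant $\beta$ such that
$$\mathbf E[H;\mathcal E]\le\eta\quad\text{whenever }\mathbf{Pr}[\mathcal E]\le6\beta. \tag{2}$$
Put $\tau=\eta^2$, $R=(K_0+3)/\beta$ and $\tilde C=(1+2\eta)C$.

**Step 2. Making the remaining items predictable.** Let $J$ be any set of items, and put $j=|J|$. Write $v=(t,\omega)$, where $t$ consists of the coordinates in $J$.

Let $\bar\mu_e$ be the power of two in $[\mu_e,2\mu_e)$, and let $\gamma$ be the largest power of two not exceeding $\beta\tau/(j+1)$. Let $\mathcal G$ be the set of $a\in P_i$ that are supported on $J$, have each $a_e$ a multiple of $\gamma/\bar\mu_e$, and satisfy $\mu\cdot a+C(a)\le R$. Then $|\mathcal G|\le G:=(2R/\gamma+1)^j$.

For a set $D$ of *deleted* items, disjoint from $J$, and for $a\in\mathcal G$, define
$$L_a(\omega)=\max\{\,\omega\cdot y-\tilde C(a+y):\ a+y\in P_i,\ y\ge0,\ y=0\text{ on }J\cup D\,\}.$$
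Let $\ell_a=\mathbf E[L_a]$. We have $-3R\le L_a$ and $t\cdot a+L_a(\omega)\le H(v)$. A maximizer $y$ satisfies
$$\omega\cdot y-(1+2\eta)C(a+y)\ge-3R,\qquad \omega\cdot y-(1+\eta)C(a+y)\le H(v).$$
Subtracting gives $\eta\,C(a+y)\le H(v)+3R$, and hence $\omega\cdot y\le3(H(v)+3R)/\eta$. So $L_a+\tilde C(a)$ is a utility function of value at most $R'=3(K_0+3R)/\eta$, whatever $D$ is.

Let $\delta$ be given by Theorem 5 for accuracy $\tau\beta/(GR')$. Start with $D=\emptyset$. While some item has influence greater than $\delta R'$ on some $L_a$, add that item to $D$. Deleting an item has the same effect as setting its value to zero, because $P_i$ is downward closed and $C$ is monotone. So each deletion lowers $\sum_a(\ell_a+\tilde C(a))$ by more than $\delta R'$. This sum lies in $[0,GR']$. Hence the process stops with $|D|\le\phi(j):=\lceil G/\delta\rceil$, a bound that depends only on $j$ and earlier constants.

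Theorem 5 now applies with an empty junta, and gives $\mathbf E|L_a-\ell_a|\le\tau\beta/G$. Call $\omega$ *typical* if $|L_a(\omega)-\ell_a|\le\tau$ for all $a\in\mathcal G$. By Markov's inequality, $\omega$ is typical with probability at least $1-\beta$.

**Step 3. Choosing $J$.** Sort the items in decreasing order of their contribution $\mathbf E[v_eX_e(v)]$. Put $j_0=0$, $j_{r+1}=j_r+\phi(j_r)$ and $k=j_{1/\eta}$. The contributions sum to at most 1. So for some $r<1/\eta$, the items in positions $j_r+1,\dots,j_{r+1}$ contribute at most $\eta$ in total.

Let $J$ consist of the first $j_r$ items, or of all items if there are fewer, and construct $D$ as in Step 2. Any $\phi(|J|)$ items outside $J$ contribute no more than the next $\phi(|J|)$ items in the order. Therefore
$$\mathbf E[v_D\cdot X_D(v)]\le\eta. \tag{3}$$

**Step 4. Constructing the menus.** Let $a(v)$ be $X_J(v)$ with each coordinate rounded down to a multiple of $\gamma/\bar\mu_e$. Call $v=(t,\omega)$ *ordinary* if:

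1. $\mu_J\cdot X_J(v)+C(X(v))+H(v)\le R$;
2. $t\cdot(X_J(v)-a(v))\le\tau$;
3. $\omega$ is typical.

Each condition fails with probability at most $\beta$. For the first, note that dropping the positive part in $\Delta_J$ gives $\mathbf E[\mu_J\cdot X_J]\le w+\Delta_J\le2$. For the second, the left side has mean at most $\gamma|J|$.

For an ordinary $v$ we have $a=a(v)\in\mathcal G$. Let $f(v)$ be
$$t\cdot a+\ell_a-\hat u(v)$$
rounded down to a multiple of $\tau$. Then $f(v)\le H(v)+\tau\le R+1$.

Put $g(v)=v\cdot X(v)-\hat u(v)-\tilde C(X(v))$, and note that $g\le H$. In the definition of $L_a(\omega)$ we may take $y$ to be the part of $X(v)$ outside $J\cup D$. Together with conditions 2 and 3, this gives
$$f(v)\ge g(v)-v_D\cdot X_D(v)-3\tau. \tag{4}$$

At most $N=G\,((R+1)/\tau+1)$ pairs $(a(v),f(v))$ have $f(v)\ge0$. For a fixed $\omega$, call such a pair *common* if it is produced by a set of ordinary types $(s,\omega)$ of conditional probability at least $\beta/N$. Let $\mathcal M_\omega$ be the menu with designated items $J\cup D$, rate $1+2\eta$, and an entry $(a,(1-\eta)f)$ for each common pair.

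The probability that $v$ is ordinary and $f(v)\ge0$, but its pair is not common, is at most $\beta$.

**Step 5. The agent's choice.** Put $U_t(a,f)=t\cdot a+\ell_a-f$. The pair of an ordinary type $v=(t,\omega)$ has $U_t\ge\hat u(v)$. If a pair is produced by an ordinary type $(s,\omega)$, then condition 2 and the rounding of $f$ give
$$U_t(a,f)\le\hat u(s,\omega)+(t-s)\cdot X_J(s,\omega)+2\tau .$$
Suppose that some common pair has $U_t(a,f)>\hat u(t,\omega)+3\tau$. Then the integrand of $\Delta_J$ exceeds $\tau$ on a set of $s$ of probability at least $\beta/N$. By Markov's inequality, this happens for a set of $(t,\omega)$ of probability at most $\Delta_JN/(\tau\beta)$. Choose $\Lambda$ to be the largest value of $N/(\tau\beta^2)$ over $j\le k$. The probability is then at most $\beta$.

Now draw $\omega$ at random, and offer $\mathcal M_\omega$ to an independent agent of type $(t,\omega')$. Let $v=(t,\omega)$. Let $\mathcal E$ be the event that $v$ is not ordinary, that $\omega'$ is not typical, or that one of the two exceptional events just described occurs. Then $\mathbf{Pr}[\mathcal E]\le6\beta$.

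Suppose that $\mathcal E$ does not occur and $f(v)\ge0$. The agent's utility from a common pair $(a,f)$ is within $\tau$ of $U_t(a,f)+\eta f$. So the pair of $v$ gives him at least $\hat u(v)+\eta f(v)-\tau$. Any pair $(a',f')$ gives him at most $\hat u(v)+\eta f'+4\tau$. The same upper bound holds for declining, with $f'=0$. His choice therefore has $f'\ge f(v)-5\tau/\eta=f(v)-5\eta$.

The seller's profit is at least the fee. By (4), it is at least
$$(1-\eta)\big(g(v)-v_D\cdot X_D(v)-8\eta\big).$$
This bound also holds when $f(v)<0$, since it is then negative. On $\mathcal E$ the profit is at least $0\ge(1-\eta)(g(v)-H(v))$. By (2) and (3), the expected profit is at least
$$(1-\eta)\big(\mathbf E[g]-10\eta\big)\ \ge\ w-\mathbf E[\hat u]-\mathbf E[C(X)]-13\eta .$$
Since $13\eta\le\epsilon w$, this is at least the target. Some $\omega$ attains the average.

The claims about size follow from the construction. For the claim about amounts, recall that $\mu_e\le2$ in the original unit of money. □

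## 5 A polynomial-time approximation algorithm

Fix $\epsilon$, take $k,\Lambda,K,\eta$ from Theorem 9, and take $B,k'$ from Lemma 8. We use an error parameter $\zeta\in(0,1)$, which will be inverse polynomial in $m$. Below, "polynomial" means polynomial in $m$ and $1/\zeta$.

### 5.1 Testing feasibility

Let $z=(z_1,\dots,z_n)$ be a profile of rules, and let $\mathcal A$ be an allocation algorithm with interim rules $X_i$. The *deficit* is
$$\mathrm{def}(z,\mathcal A)=\sum_i\mathbf E\big\|(z_i(v_i)-X_i(v_i))^+\big\|_1,$$
and $\mathrm{def}(z)$ is its infimum over $\mathcal A$.

*Weights* are functions $b_i$ from the types of agent $i$ to $[0,1]^{E_i}$. We write $b(v)=(b_i(v_i))_i$ and define
$$\mathrm{gap}(b,z)=\mathbf E\big[b(v)\cdot z(v)-h(b(v))\big].$$
Every algorithm satisfies $b(v)\cdot\mathcal A(v)\le h(b(v))$. Therefore
$$\mathrm{gap}(b,z)\le\mathrm{def}(z)\quad\text{for all weights } b. \tag{5}$$

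The following process supplies an approximate converse. It starts from $b^1=0$. In round $t=1,\dots,T$ we are given a profile $z^t$, which may depend on $b^t$. We draw a type profile $r^t$ and store the vector $b^t(r^t)$. For *every* type $v_i$ we define
$$x_i^t(v_i)=\mathcal O\big(b_i^t(v_i),\,b_{-i}^t(r^t_{-i})\big)_i,$$
and we let $b_i^{t+1}(v_i)$ be the projection of
$$b_i^t(v_i)+\big(z_i^t(v_i)-x_i^t(v_i)\big)/\sqrt T$$
onto $[0,1]^{E_i}$.

The weights are never tabulated. The update for a type uses only that type's own iterates and the stored vectors. So we can evaluate $b_i^t(v_i)$ by *replaying* the earlier rounds, with one oracle call per round.

**Lemma 10** *Let $\bar z=\operatorname{avg}_tz^t$ and $\mathcal A(v)=\operatorname{avg}_t\mathcal O(b^t(v))$. Then*
$$\mathbf E[\mathrm{def}(\bar z,\mathcal A)]\le\operatorname{avg}_t\mathbf E[\mathrm{gap}(b^t,z^t)]+2m/\sqrt T .$$

*Proof:* Let $\bar x_i=\operatorname{avg}_tx_i^t$. For each type, Fact 3 gives
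$$\|(\bar z_i-\bar x_i)^+\|_1\le\operatorname{avg}_t\,b_i^t\cdot(z_i^t-x_i^t)+|E_i|/\sqrt T .$$
Given the past, $x_i^t(v_i)$ has mean $\mathbf E_{v_{-i}}[\mathcal O(b^t(v))_i]$. So $\sum_ib_i^t\cdot x_i^t$ has the same expectation as $h(b^t(v))$. Moreover, each coordinate of $\bar x_i(v_i)$ differs from the interim rule of $\mathcal A$ by an average of $T$ martingale differences bounded by 1. That average has expected absolute value at most $1/\sqrt T$. Sum over the agents. □

### 5.2 Solving the relaxation

**Lemma 11** *In polynomial time we can compute explicit rules $z_i$, and functions $\hat u_i\ge0$, such that*
$$\mathbf E\Big[\sum_i\mathcal S(z_i,\hat u_i)\Big]\ge\mathcal R^*-2\epsilon\mathcal W-2\zeta\qquad\text{and}\qquad\mathbf E[\mathrm{def}(z)]\le\zeta .$$

*Proof:* Represent $\hat u_i$ as a linear combination of the indicators of all bucket patterns on at most $k'$ of agent $i$'s items. The coefficients lie in $[0,2mB^{k'}]$. There are polynomially many of them, and we collect them for all agents in a vector $g$.

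Let $\alpha_i$ be a distribution over the sets $J\subseteq E_i$ with $|J|\le k$. Let $\Psi(z,g,\alpha)$ be the total score, with each maximum over $J$ replaced by the average under $\alpha_i$. This function is concave in $(z,g)$ and linear in $\alpha$. Its minimum over $\alpha$ is the total score.

Apply Lemma 8 to a mechanism with revenue at least $\mathcal R^*-\zeta$. We obtain $(z^*,g^*)$ with $\mathrm{def}(z^*)=0$ and total score $S^*\ge\mathcal R^*-2\epsilon\mathcal W-\zeta$. We may assume that $S^*\ge0$, since the zero solution has score zero.

Put $\Gamma=3m/\zeta$, and run the process of Section 5.1. Alongside it, update $(z^t,g^t)$ by projected supergradient ascent on
$$\Psi(z,g,\alpha^t)-\Gamma\,\mathbf E[b^t(v)\cdot z(v)],$$
and update $\alpha^t$ by projected gradient descent on $\Psi(z^t,g^t,\alpha)$. Both use step size $1/\sqrt T$.

We estimate the gradients from two fresh types $s_i,s'_i$ for each agent in each round. The steps for $g$ and $\alpha$ evaluate the integrands at $v=s_i$, and take the resampled coordinates from $s'_i$. The rules $z$ carry the $L^2$ norm, so their step and their projection onto $P_i$ are performed separately at each type. The step at a type $v$ also takes the resampled coordinates from $s'_i$. Hence $z^t$ can be evaluated by replay, together with $b^t$.

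These estimates are unbiased. By Fact 1 they have polynomially bounded second moments, and all the domains have polynomial diameter. Write $\xi$ for any quantity bounded by a polynomial divided by $\sqrt T$. Fact 3, with comparator $(z^*,g^*)$, gives
$$\mathbf E\operatorname{avg}_t\big[\Psi(z^t,g^t,\alpha^t)-\Gamma\,\mathrm{gap}(b^t,z^t)\big]\ge S^*-\xi .$$
Here we used $\Psi(z^*,g^*,\alpha^t)\ge S^*$ and $\mathrm{gap}(b^t,z^*)\le0$.

Each of the polynomially many coordinates of the average estimated $\alpha$-gradient is within $\xi$, in expectation, of the average true gradient. So Fact 3 and concavity also give
$$\mathbf E\operatorname{avg}_t\Psi(z^t,g^t,\alpha^t)\le\mathbf E\min_\alpha\Psi(\bar z,\bar g,\alpha)+\xi ,$$
where bars denote averages over the rounds.

Output $(\bar z,\bar g)$. Combining the two bounds with Lemma 10, its expected total score minus $\Gamma\,\mathbf E[\mathrm{def}(\bar z)]$ is at least $S^*-\xi$. Choose $T$ so that this error is at most $\zeta$. Both claims follow, because the total score never exceeds $2m$.

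In the discrete model we round the iterates to polynomially many bits. Rounding $z$ downward keeps it in $P_i$, and the errors are absorbed in $\xi$. □

### 5.3 Replacing rules by menus

The rules of Lemma 11 are not incentive compatible. We replace them one agent at a time. A *mixture* of menus gives each type the weighted average of his purchases and of his payments from those menus. A mixture is again incentive compatible and individually rational.

**Lemma 43** is not needed for agents other than the one being replaced: their rules stay fixed throughout. We state the replacement step as follows.

**Lemma 12** *Given an explicit profile $z$ and an agent $i$, we can compute in polynomial time a mixture of junta menus for agent $i$, with explicit rule $z'_i$, and an explicit allocation algorithm $\mathcal A$. For every $\hat u_i\ge0$, the expected revenue of the mixture is at least $\mathcal S(z_i,\hat u_i)-O(\zeta)$. Moreover,*
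$$\mathbf E\big[\mathrm{def}((z'_i,z_{-i}),\mathcal A)\big]\le\mathrm{def}(z)+O(\zeta).$$

*Proof:* Run the process of Section 5.1 with $z^t_{-i}=z_{-i}$. In each round, choose $z_i^t$ as follows.

*The cost function.* Draw polynomially many profiles of the other agents, and let $d^1,\dots,d^M$ be their weights under $b^t$. For $b\in[0,1]^{E_i}$, put $\hat h(b)=\operatorname{avg}_lh(b,d^l)$.

The function $h(\cdot,d)$ takes values in $[0,m]$ and is 1-Lipschitz in $\ell_1$. Apply Hoeffding's inequality on a net of size $(m/\zeta)^{O(m)}$. With probability at least $1-\zeta/m$, the function $\hat h$ is then within $\zeta$ of $\mathbf E[h(\cdot,b^t_{-i}(v_{-i}))]$ everywhere. Define
$$C(x)=\max_{b\in[0,1]^{E_i}}\big[b\cdot x-\hat h(b)+\hat h(0)\big].$$
This is a convex cost function with values in $[0,m]$. By the minimax theorem,
$$C(x)=\min_{y^1,\dots,y^M\in P}\Big[\hat h(0)-\operatorname{avg}_l\,d^l\cdot y^l_{-i}+\big\|(x-\operatorname{avg}_ly^l_i)^+\big\|_1\Big].$$
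So $C(x)$ is the externality of serving $x$ against the sampled bids $d^l$, with any shortfall charged at unit price. The best purchase under an entry of a junta menu is a linear program over $P$.

For any rule $Y$, maximizing separately at each type shows that
$$\max_{b_i}\ \mathrm{gap}\big((b_i,b^t_{-i}),(Y,z_{-i})\big)=\mathbf E[C(Y)]+Z\pm\zeta,$$
where $Z$ does not depend on $Y$. Applying this to $Y=z_i^t$ and to $Y=z_i$, and using (5), we get
$$\mathrm{gap}(b^t,z^t)\le\mathrm{def}(z)+\mathbf E[C(z_i^t)]-\mathbf E[C(z_i)]+2\zeta. \tag{6}$$

*The candidates.* List all junta menus for $C$ of the following form. There are at most $K$ designated items and $K$ entries. Fees are at most $2mK$. Fees and amounts are multiples of the largest power of two not exceeding $\zeta/K$. The rate is a multiple of $\eta\zeta/m$ and is at most $6m/\zeta$. The list has polynomial length and includes the empty menu.

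Let $S=\mathcal S(z_i,\hat u_i)\le2m$ and $c_0=\mathbf E[C(z_i)]\le m$. We claim that for every $\lambda\ge0$, some candidate satisfies
$$\text{revenue}-\lambda\cdot(\text{expected cost})\ \ge\ S-\zeta-\lambda(c_0+\zeta).$$
If $\lambda\ge2m/\zeta$, or if $\mathbf E[v_i\cdot z_i]\le\zeta$, the empty menu does. Otherwise round $\lambda$ up to a multiple $\lambda'$ of $\zeta/m$, and apply Theorem 9 to the cost function $\lambda'C$. The resulting menu is a candidate, and $(\lambda'-\lambda)c_0\le\zeta$. This proves the claim.

By linear programming duality, some distribution over the candidates has revenue at least $S-\zeta$ and expected cost at most $c_0+\zeta$.

*The choice.* Payments and costs are polynomially bounded. So with probability at least $1-\zeta/m$ we can estimate, to within $\zeta$, the number $c_0$ and the revenue and cost of every candidate. Choose the distribution of greatest estimated revenue among those whose estimated cost exceeds the estimate of $c_0$ by at most $3\zeta$. Let $z_i^t$ be the rule of the corresponding mixture.

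Its revenue is at least $S-3\zeta$. By convexity of $C$, it satisfies $\mathbf E[C(z_i^t)]\le c_0+5\zeta$. Hence (6) gives $\mathrm{gap}(b^t,z^t)\le\mathrm{def}(z)+7\zeta$. If some estimate fails, the revenue is still non-negative and the gap is at most $m$, so failures cost $O(\zeta)$ in expectation.

Let $z'_i=\operatorname{avg}_tz_i^t$, and apply Lemma 10 with $T\ge m^2/\zeta^2$. □

The mixture is stored as a list of menus and sampled bids. Evaluating it does not refer to any earlier rule, so repeated use of Lemma 12 does not compound the running time.

### 5.4 Exact implementation

It remains to deliver the promised lotteries exactly, although $\mathcal A$ covers them only approximately.

**Lemma 13** *Suppose that each agent has an explicit, incentive compatible and individually rational single-agent mechanism $(z_i,p_i)$, with $p_i\ge0$. Let $\mathcal A$ be an explicit allocation algorithm. For all positive integers $L,M$ there is a mechanism, running in time polynomial in $m,L,M$, whose interim rules and payments are exactly $\theta(z_i,p_i)$. The factor $\theta$ does not depend on the agent or his report, and*
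$$\theta\ge1-2n/L-L^2\big(\mathrm{def}(z,\mathcal A)+m/\sqrt M\big).$$
*The mechanism is BIC and ex post individually rational.*

*Proof:* Fix agent $i$'s report, and write $z_i$ for the lottery promised to it. A *trial* is his share under $\mathcal A$ when the other types are drawn afresh. A *batch* is the average $\hat X$ of $M$ independent trials. A batch is *short* if $\|(z_i-\hat X)^+\|_1>1/L$. The mechanism proceeds as follows.

1. Draw $L$ batches for each agent. He *objects* if one of them is short.
2. For each agent, draw a *stand-in* type from his prior and apply the same test to it. He is *benched* if the stand-in objects. An agent is *eligible* if he is not benched and no other agent objects. Only eligible agents receive anything.
3. An eligible agent who objects receives $z_i$.
4. If nobody objects, run $\mathcal A$ on the reports, with stand-ins replacing the benched agents. For each eligible agent, form a batch $\hat X$ from his share $x_i$ in this run and $M-1$ new trials. If it is not short, he receives, of each of his items $e$, the amount
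$$x_e\min\{1,z_e/\hat X_e\}+(z_e-\hat X_e)^+ .$$
The first term is zero when $\hat X_e=0$.
5. For each eligible agent, draw $L+1$ new batches. If exactly one is short, add $z_i/(L+1)$ to what he receives.
6. Divide all amounts by $1+2n/L$, and draw a feasible set with these marginals.

*Feasibility.* Step 3 serves at most one agent and excludes Step 4. The first terms in Step 4 form a point of $P$. Each agent's second terms lie in $P/L$, because $P$ contains the unit vectors. His addition in Step 5 also lies in $P/L$. So the total before Step 6 lies in $(1+2n/L)P$.

*Exactness.* Let $o_j$ be the probability that a truthful agent $j$ objects. Agent $i$ is eligible with probability $\pi=\prod_j(1-o_j)$, whatever he reports.

Condition on agent $j$ not objecting. With probability $o_j$, his input to $\mathcal A$ is a type conditioned on objecting. Otherwise it is a type conditioned on not objecting. This input therefore has exactly the prior distribution, independently across agents.

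It follows that in Step 4 the share $x_i$ is exchangeable with the other $M-1$ trials. Given $\hat X$, it has mean $\hat X$. So when the batch is not short, the agent receives $\min\{\hat X_e,z_e\}+(z_e-\hat X_e)^+=z_e$ in expectation.

Let $\sigma$ be the probability that a batch is short. Before Step 6, an eligible agent receives in expectation
$$\Big[\big(1-(1-\sigma)^L\big)+(1-\sigma)^{L+1}+\sigma(1-\sigma)^L\Big]z_i=z_i .$$
His interim rule is thus $\theta z_i$, where $\theta=\pi/(1+2n/L)$.

By Markov's inequality and a union bound, $o_j\le L^2\,\mathbf E\|(z_j-\hat X)^+\|_1$. Each coordinate of a batch has standard deviation at most $1/\sqrt M$. Hence $\sum_jo_j\le L^2(\mathrm{def}(z,\mathcal A)+m/\sqrt M)$, which gives the bound on $\theta$.

*Payments.* Charge agent $i$ the fraction $p_i/(v_i\cdot z_i)\in[0,1]$ of his reported value for the set he receives. Charge nothing if the denominator is zero. His interim payment is $\theta p_i$, and he never pays more than his reported value. Scaling by $\theta$ preserves incentive compatibility. □

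### 5.5 Our algorithm

**Definition 5 (Junta Menu Algorithm)**
1. *Compute a profile $z$ by Lemma 11.*
2. *For $i=1,\dots,n$, replace the rule of agent $i$ by a mixture of junta menus, using Lemma 12.*
3. *Implement the final profile by Lemma 13, using the allocation algorithm from the last replacement.*

In the last replacement every rule comes from a menu. The resulting mechanism therefore depends only on the reported values, and not on quantiles. We combine Corollary 7 with Lemmas 11, 12 and 13 to get the main theorem of the paper.

**Theorem 14** *Fix a tail modulus and $\epsilon_0\in(0,1)$. There is a randomized polynomial-time algorithm that, given an instance of BMAP with thin tails and an oracle for maximum-weight sets in $\mathcal F$, outputs a polynomial-time mechanism with expected revenue at least $(1-\epsilon_0)\mathcal R^*$. For every outcome of the algorithm's coins, the mechanism is exactly BIC and ex post individually rational.*

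*Proof:* After Step 2, the expected total revenue of the mixtures is at least $\mathcal R^*-2\epsilon\mathcal W-O(n\zeta)$, and the expected deficit is $O(n\zeta)$. By individual rationality, the total revenue of the mixtures never exceeds $\sum_e\mu_e\le2m$. So Step 3 loses at most
$$2m\,\mathbf E[1-\theta]\le2m\Big(2n/L+L^2\big(O(n\zeta)+m/\sqrt M\big)\Big).$$

Take $\epsilon=c\epsilon_0/32$. By Corollary 7, $2\epsilon\mathcal W\le\epsilon_0\mathcal R^*/2$. Now choose $L$, and then $M$ and $1/\zeta$, polynomial in $m$, so that the remaining losses total at most $\epsilon_0q_*/2\le\epsilon_0\mathcal R^*/2$. The incentive guarantees of Lemma 13 do not depend on the accuracy of any estimate. □

Maximum-weight matchings, and maximum-weight common independent sets of two matroids, can be found in polynomial time. We obtain the following.

**Corollary 15** *With independent thin-tailed values, and in particular with MHR values, optimal revenue has a polynomial-time approximation scheme for:*
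- *any number of unit-demand bidders, with arbitrary supplies of the goods;*
- *any number of additive bidders, with a matroid constraint on each bidder's bundle and on each good's recipients;*
- *one buyer who is additive subject to any downward-closed constraint, given a demand oracle.*

In the last case, and whenever a constraint limits what an agent can use, nothing is lost by encoding it in $\mathcal F$. Giving an agent only the part of his bundle that he would use according to his report leaves truthful utility unchanged, and it can only lower the utility of a misreport.

## 6 Conclusions

For independent thin-tailed values, nearly optimal revenue maximization reduces to welfare maximization in polynomial time, under every downward-closed constraint. Several questions remain open.

- Does the reduction extend to power-law tails? Theorem 5 does not: the maximum of many Pareto values is far from every junta. One would need polynomially many menu entries, and the union bound in Step 2 of Theorem 9 would then fail.

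- Can the running time be made $f(\epsilon)\cdot\mathrm{poly}(m)$? The exponent comes from enumerating small sets of items and candidate menus, and the size of those sets comes from an iterated pigeonhole argument.

- Is there a similar scheme for the optimal dominant-strategy mechanism? Our fees are accepted on the basis of interim utilities, so they rely on the Bayesian solution concept.

- Can independence be relaxed to a model with a few common factors? Our rounding discards items one at a time, which has no direct analogue for a factor shared by many items.

## References

Alaei, S., 2014. Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers. SIAM Journal on Computing 43.

Alon, N., Fischer, E., Krivelevich, M., Szegedy, M., 2000. Efficient testing of large graphs. Combinatorica 20.

Austin, T., 2016. On the failure of concentration for the $\ell^\infty$-ball. Israel Journal of Mathematics 211.

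Babaioff, M., Immorlica, N., Lucier, B., Weinberg, S. M., 2020. A simple and approximately optimal mechanism for an additive buyer. Journal of the ACM 67.

Balcan, M.-F., Blum, A., Hartline, J., Mansour, Y., 2005. Mechanism design via machine learning. In: Proceedings of FOCS.

Bhawalkar, K., Mertzanidis, M., Mohan, D., Psomas, A., 2024. Mechanism design via the interim relaxation. arXiv:2407.12699.

Blackwell, D., 1956. An analog of the minimax theorem for vector payoffs. Pacific Journal of Mathematics 6.

Bowers, R., Garbea, M., Pountourakis, E., Taggart, S., 2025. Polynomial-time approximation schemes via utility alignment: Unit-demand pricing and more. arXiv:2506.20030.

Cai, Y., Daskalakis, C., 2011. Extreme-value theorems for optimal multidimensional pricing. In: Proceedings of FOCS. arXiv:1106.0519.

Cai, Y., Daskalakis, C., Weinberg, S. M., 2012. Optimal multi-dimensional mechanism design: Reducing revenue to welfare maximization. In: Proceedings of FOCS. arXiv:1207.5518.

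Cai, Y., Devanur, N., Weinberg, S. M., 2016. A duality based unified approach to Bayesian mechanism design. In: Proceedings of STOC.

Cai, Y., Huang, Z., 2013. Simple and nearly optimal multi-item auctions. In: Proceedings of SODA. arXiv:1210.3560.

Cai, Y., Oikonomou, A., Zhao, M., 2022. Computing simple mechanisms: Lift-and-round over marginal reduced forms. In: Proceedings of STOC. arXiv:2111.03962.

Cai, Y., Zhao, M., 2017. Simple mechanisms for subadditive buyers via duality. In: Proceedings of STOC.

Chawla, S., Hartline, J., Kleinberg, R., 2007. Algorithmic pricing via virtual valuations. In: Proceedings of EC.

Chawla, S., Hartline, J., Malec, D., Sivan, B., 2010. Multi-parameter mechanism design and sequential posted pricing. In: Proceedings of STOC. arXiv:0907.2435.

Chawla, S., Malec, D., Sivan, B., 2015. The power of randomness in Bayesian optimal mechanism design. Games and Economic Behavior 91.

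Chen, X., Diakonikolas, I., Orfanou, A., Paparas, D., Sun, X., Yannakakis, M., 2015. On the complexity of optimal lottery pricing and randomized mechanisms. In: Proceedings of FOCS.

Daskalakis, C., Deckelbaum, A., Tzamos, C., 2014. The complexity of optimal mechanism design. In: Proceedings of SODA.

Daskalakis, C., Weinberg, S. M., 2012. Symmetries and optimal multi-dimensional mechanism design. In: Proceedings of EC. arXiv:1112.4006.

Dughmi, S., Hartline, J., Kleinberg, R., Niazadeh, R., 2021. Bernoulli factories and black-box reductions in mechanism design. Journal of the ACM 68.

Feldman, V., Vondrák, J., 2016. Optimal bounds on approximation of submodular and XOS functions by juntas. SIAM Journal on Computing 45.

Friedgut, E., 1998. Boolean functions with low average sensitivity depend on few coordinates. Combinatorica 18.

Grötschel, M., Lovász, L., Schrijver, A., 1988. Geometric Algorithms and Combinatorial Optimization. Springer.

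Hartline, J., Kleinberg, R., Malekian, A., 2011. Bayesian incentive compatibility via matchings. In: Proceedings of SODA.

Jin, Y., Lu, P., 2026. Benchmark-tight approximation ratio of simple mechanism for a unit-demand buyer. arXiv:2606.10169.

Kothari, P., Mohan, D., Schvartzman, A., Singla, S., Weinberg, S. M., 2019. Approximation schemes for a unit-demand buyer with independent items via symmetries. In: Proceedings of FOCS. arXiv:1905.05231.

Myerson, R., 1981. Optimal auction design. Mathematics of Operations Research 6, 58–73.

O'Donnell, R., 2014. Analysis of Boolean Functions. Cambridge University Press.

Yao, A. C.-C., 2015. An $n$-to-1 bidder reduction for multi-item auctions and its applications. In: Proceedings of SODA.

Zinkevich, M., 2003. Online convex programming and generalized infinitesimal gradient ascent. In: Proceedings of ICML.
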